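\documentclass[preprint]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cW}{\mathcal{W}}
\newtheorem{THE}{Theorem}
\newtheorem{PRO}[THE]{Proposition}
\newtheorem{LEM}[THE]{Lemma}
\newtheorem{COR}[THE]{Corollary}
\newtheorem{CLM}{Claim}
\theoremstyle{definition}
\newtheorem{DEF}[THE]{Definition}

\begin{document}
\begin{frontmatter}
\title{The Complexity Landscape of Backdoors\\ to Total Unimodularity for ILP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Integer Linear Programming (ILP) is tractable when the constraint matrix is totally unimodular, and when the number of variables is fixed. We study instances that become totally unimodular after a \emph{backdoor} of constant size is removed.

We show that ILP is solvable in deterministic polynomial time if the backdoor consists of $k$ variables with arbitrary coefficients, $k$ congruences with moduli at most $\Delta$, and $k$ inequalities each of which creates subdeterminants of at most $\Delta$, for all fixed $k$ and $\Delta$. All numbers may be given in binary. In particular, the conjecture that ILP is tractable for bounded subdeterminants holds for every matrix that is totally unimodular up to a constant number of rows and columns. Simple reductions show that neither use of $\Delta$ can be dropped and that fixed-parameter tractability is unlikely.
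\end{abstract}

\begin{keyword}
Integer Linear Programming, backdoors, total unimodularity, bounded subdeterminants
\end{keyword}
\end{frontmatter}

\section{Introduction}

Integer Linear Programming is a common target language for hard optimization problems, so every tractable fragment of it yields algorithms for many problems at once. We use the following form.

\begin{center}
\fbox{\parbox{0.93\columnwidth}{\textsc{Integer Linear Programming}\\[3pt]
Input: An integer matrix $A$ and integer vectors $b,c$.\\
Task: Minimize $c^\top x$ over all integer vectors $x$ with $Ax\le b$.}}
\end{center}

The two classical fragments are totally unimodular (TU) matrices~\cite{Sch} and a fixed number of variables~\cite{Len}. Ganian and Ordyniak~\cite{GO} added a third, bounded treedepth with bounded coefficients, and showed that treewidth cannot replace treedepth. They proposed backdoors, small parts of an instance whose removal leaves a tractable one, as the next source of algorithms.

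Backdoors to total unimodularity are well understood only if they consist of variables alone: then the other variables can be relaxed, and Lenstra's mixed-integer algorithm applies. One additional inequality or congruence defeats this argument. Such constraints are central to Shevchenko's conjecture that ILP is polynomial-time solvable when all subdeterminants are bounded by a constant $\Delta$. The conjecture is open for every $\Delta\ge3$; see~\cite{FGH}.

\paragraph{Our contribution}
Theorem~\ref{thm:main} gives a polynomial-time algorithm for backdoors that contain variables, inequalities and congruences together. It extends both classical fragments, and it proves Shevchenko's conjecture for all matrices that become TU after deleting a constant number of rows and columns (Corollary~\ref{cor:main}). It does not settle the conjecture in general. Table~\ref{tab} lists the resulting landscape.

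\begin{table}[h]
\centering
\begin{tabular}{l|l|l}
Backdoor & fixed $k$ and $\Delta$ & fixed $k$, no bound $\Delta$\\ \hline
variables & P~\cite{Len} & P~\cite{Len}\\
inequalities & P (Thm~\ref{thm:main}) & NP-hard (Prop~\ref{pro:np})\\
congruences & P (Thm~\ref{thm:main}) & NP-hard (Prop~\ref{pro:np})\\
all three & P (Thm~\ref{thm:main}) & NP-hard (Prop~\ref{pro:np})
\end{tabular}
\caption{ILP with a backdoor of size $k$ to total unimodularity. Here $\Delta$ bounds the moduli and the subdeterminants created by each inequality. With $k$ as the parameter, the last two rows are W[1]-hard for $\Delta=2$ (Proposition~\ref{pro:w1}).}
\label{tab}
\end{table}

\paragraph{Related Work}
Artmann, Weismantel and Zenklusen~\cite{AWZ} solved the case $\Delta=2$ by treating TU systems with one parity constraint. Like them, we use Seymour's decomposition~\cite{Sey}. For congruences of total modulus at most $4$, feasibility can be decided in randomized polynomial time~\cite{NSZ,NNSZ}. N\"agele, Sudakov and Zenklusen~\cite{NSuZ} minimized submodular functions under a congruence with a prime power modulus by guessing a few elements. We use this kind of algorithm for cographic pieces, but need another analysis, since theirs fails for other moduli~\cite{BGG}.

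Shevchenko's conjecture is known for matrices with two nonzero entries per row~\cite{FJWY}, also with a constant number of additional rows and columns~\cite{Kob}. Aprile et al.~\cite{AFJ} raised the case of TU matrices with additional rows and columns, and solved it for transposed network matrices.

Backdoors for ILP have been studied for other base classes, including small components~\cite{DEG} and matching~\cite{LL}. Our treatment of variables and inequalities rests on the fact that value functions are convex on residue classes. This idea comes from work on block-structured programs~\cite{CKL,ER}, and in the form closest to ours from Ligthart~\cite{Lig}. We need a period that does not depend on the size of the TU part.

\section{Preliminaries}

Throughout, $G$ is a fixed abelian group of order $m\ge2$, and $k$ and $\Delta$ are fixed. A quantity is \emph{bounded} if it is at most a function of these constants; $O$ and $\Omega$ hide such factors. To \emph{guess} an object is to try all of polynomially many candidates and keep the best feasible result.

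Coordinates, elements and arcs carry labels $\gamma$ in $G$. The \emph{residue} of a vector, set or walk is the corresponding sum of labels. Any $m$ elements of $G$ contain a nonempty subsequence with sum $0$. Hence every sum equals a subsum with fewer than $m$ terms.

\subsection{Integer Linear Programming}

A matrix is \emph{totally $\Delta$-modular} if it is integral and all its subdeterminants have absolute value at most $\Delta$.

\begin{DEF}\label{def}
A program with a \emph{$(k,\Delta)$-backdoor} minimizes a linear function of $(x,t)\in\Z^n\times\Z^k$ subject to
\[ Tx+Bt\le b,\qquad Wx+Ct\le b', \]
and at most $k$ linear congruences in $(x,t)$ with moduli at most $\Delta$. Here $T$ is TU, $W$ has at most $k$ rows, and appending any one row of $W$ to $T$ gives a totally $\Delta$-modular matrix. The integer matrices $B$ and $C$ are arbitrary.
\end{DEF}

\begin{PRO}[\cite{VGZC}]\label{pro:convic}
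For fixed $k$, a convex function can be minimized over the points of $\Z^k$ in a ball of radius $R$ in time polynomial in $\log R$, using only comparisons of its values at integer points.
\end{PRO}

\begin{PRO}[\cite{Hen}]\label{pro:hensley}
A $k$-dimensional lattice simplex with exactly one interior lattice point has volume bounded in terms of $k$.
\end{PRO}

\subsection{Regular Lattices and Stars}

A \emph{regular lattice} is a set $L=\{x\in\Z^E:Ax=0\}$ with $A$ TU. A sum is \emph{conformal} if no coordinate takes opposite signs in two terms. The \emph{circuits} of $L$ are its nonzero $\{0,\pm1\}$-vectors of minimal support, and every vector of $L$ is a conformal sum of circuits. Linear optimization over a translate of $L$ within a box takes polynomial time~\cite{Sch}.

A \emph{block} $\lambda$ consists of a set of coordinates, a lattice $L_\lambda$ on them, a set $V_\lambda$ of at most three \emph{terminals}, and a linear \emph{boundary} map $\partial$ from $L_\lambda$ to the vectors in $\Z^{V_\lambda}$ with sum $0$. The \emph{unit} $a\to b$ is the vector with $-1$ at $a$ and $+1$ at $b$. We require that every vector of $L_\lambda$ is a conformal sum of \emph{pieces}, that is, vectors of $L_\lambda$ whose boundary is $0$ or a unit. Viewing pieces as arcs on three vertices gives:
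\begin{equation}\label{eq:part}
\text{if $(\partial z)_a<0<(\partial z)_b$, then $z$ has a conformal summand with boundary $a\to b$.}
\end{equation}

Suppose the coordinates are partitioned into blocks with terminals in a set $V$. A \emph{flow star} is the set of all $x\in\bigoplus L_\lambda$ with $\sum_\lambda\partial x_\lambda=0$. A \emph{potential star} is the set of all $x\in\bigoplus L_\lambda$ whose boundaries are induced by some $\pi\in\Z^V$. This means $\partial x_\lambda=(\pi_b-\pi_c,\pi_c-\pi_a,\pi_a-\pi_b)$ for terminals $(a,b,c)$, and $\partial x_\lambda=(\pi_b-\pi_a,\pi_a-\pi_b)$ for terminals $(a,b)$. A $0/1$ potential induces $0$ or a unit. We need Seymour's theorem in the following form.

\begin{PRO}\label{pro:seymour}
Given a regular lattice, one can compute in polynomial time a tree and an assignment of the coordinates to its nodes with the following properties, after adding coordinates fixed to $0$. The two sides of each tree edge are blocks, and the lattice consists of the pairs of their vectors with opposite boundaries. At each node, take as blocks its own coordinates and the far sides of its edges. Then the lattice is a flow star or a potential star on these blocks, or at most ten of them have terminals.
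\end{PRO}

\begin{proof}
Dinitz and Kortsarz~\cite{DK} compute a tree of graphic matroids, cographic matroids and parallel extensions of restrictions of $R_{10}$, whose 1-, 2- and 3-sums along the tree edges give the matroid of $L$. Splitting off parallel classes leaves at most ten elements at nodes of the last kind.

As in~\cite{AF}, we need the triangles used at cographic nodes to surround vertices. We may assume that such a node comes from a subdivision of a 3-edge-connected graph, where the order of elements on a subdivided edge is arbitrary. Its triangles are 3-edge cuts of this graph, and these do not cross. If a used cut has two or more vertices on each side, split the node by a 3-sum along that cut, keeping each used triangle on one side. This happens a linear number of times. If several used triangles surround one vertex, move them to a new graphic node, a triangle with parallel edges. Finally, place the elements of each used triangle next to its vertex, and subdivide with elements fixed to $0$ so that the three neighbors are new vertices.

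Gluing TU representations along common elements or triangles gives a TU representation of the sum, and this representation is unique up to signs and row operations~\cite{Oxl}. For one side of a tree edge, let $L_\lambda$ consist of the integer combinations of its columns that lie in the span of the shared elements, and let $\partial$ be the value of the combination. Decompose a vector into circuits of the contraction by the shared elements. The value of each is $0$ or $\pm$ a shared column, because a regular matroid has no four-point line. Thus each side is a block. Graphic nodes give flow stars. Cographic nodes give potential stars, the terminals of a triangle being the three neighbors of its vertex.
\end{proof}

Changing the graph at a node keeps the lattice regular. We can therefore still optimize in polynomial time after prescribing potentials on some vertices (add edges), or the boundary of a block at some terminals (split vertices).

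\subsection{Digraphs and Walls}

A \emph{flow of size $t$} is an arc-disjoint union of cycles and at most $t$ paths. Its \emph{boundary} is its vector of excesses. Its \emph{residual digraph} is obtained by reversing its arcs and negating their costs and labels. The \emph{congestion} of a family of walks is the largest total number of visits to a vertex.

For a subgroup $H$, a digraph is \emph{$H$-balanced} if it has a \emph{gauge} $\omega:V\to G/H$ with $\omega(v)-\omega(u)\equiv\gamma(uv)$ on every arc. The least such $H$ is the \emph{group} of the digraph. It is the same for all residual digraphs. For a strongly connected digraph it is generated by the residues of the directed cycles.

A (cylindrical) \emph{wall} of order $w$ consists of disjoint cycles $C_1,\dots,C_w$, the \emph{rings}, and $2w$ disjoint paths, the \emph{spokes}. Each spoke meets each ring in a path, whose ends are \emph{nails}. The spokes appear in the same cyclic order on all rings, and they alternately pass the rings in increasing and in decreasing order. A \emph{subwall} is a wall made of some of the rings and trimmed spokes. A vertex set is \emph{well-linked} if any two of its subsets of equal size $s$ are joined by $s$ disjoint paths.

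\begin{PRO}[{\cite{KK}, as stated in~\cite{KKKX}}]\label{pro:wall}
For every $w$ there is $n$ such that a digraph with a well-linked set $R$ of size $n$ contains a wall of order $w$ in which any $w$ nails have $w$ disjoint paths to $R$ and $w$ disjoint paths from $R$.
\end{PRO}

\begin{PRO}[Scarf's lemma~\cite{Sca,AhF}]\label{pro:scarf}
Let every vertex of a hypergraph have a positive capacity and a ranking of its incident edges. There are nonnegative edge weights within the capacities such that every edge $e$ has a saturated vertex at which no edge of positive weight ranks below $e$.
\end{PRO}

\begin{LEM}\label{lem:menger}
Let $l\ge0$ be arc lengths, $A,B$ disjoint vertex sets and $M$ a positive integer. Either there are $M$ arc-disjoint $A$--$B$ paths of length at most $1$, or there are arc weights $\mu\ge0$ of total less than $M$ such that every $A$--$B$ path has $(l+\mu)$-length at least $1$.
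\end{LEM}

\begin{proof}
Maximize $\sum_P x_P(1-l(P))$ over path packings with unit arc capacities. This is a minimum-cost flow problem, so it has an integral optimum. If the value is at least $M$, we obtain the paths. Otherwise take a dual optimum.
\end{proof}

\section{Exploiting Backdoors to Solve ILP}

\begin{THE}\label{thm:main}
For all fixed $k$ and $\Delta$, programs with a $(k,\Delta)$-backdoor can be solved in polynomial time.
\end{THE}

We first remove the variables and inequalities of the backdoor, at the price of further congruences. We then treat one star at a time. Every way of making the optimum cheaper must change its residue. We show that this forces all such improvements to meet a small set of vertices in a potential star, and a small fractional set of arcs in a flow star. In both cases a bounded number of guesses turns the problem into linear programs.

\subsection{Variables and Inequalities}

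Let $Q(j,G)$ be the following problem. Minimize a linear cost over a translate of a regular lattice within a finite box, subject to $\gamma(x)=r$ and $j$ equations $w_i(x)=b_i$. Here $w_i$ is integral and $|w_i|\le\Delta$ on all circuits.

We use two facts about sums. By Dickson's lemma, every zero-sum sequence over a fixed finite subset of $\Z^j\times G$ splits into zero-sum subsequences of bounded length. Moreover:
\begin{equation}\label{eq:bundle}
\text{integers in $[1,R]$ with total at least $2R\cdot R!$ have a subsum equal to $R\cdot R!$.}
\end{equation}
Indeed, bundling equal numbers into sums $R!$ leaves less than $R\cdot R!$ unused.

\begin{LEM}\label{lem:rows}
If $Q(0,G)$ is in polynomial time for every $G$, then so is $Q(j,G)$ for all $j$ and $G$.
\end{LEM}

\begin{proof}
We use induction on $j$. Let $\phi(s)$ be the optimum when $b_j$ is replaced by $s$, and let $x,x'$ be optimal for $s<s'$. Write $x'-x$ as a conformal sum of circuits, and split it into subsums of bounded length on which $\gamma,w_1,\dots,w_{j-1}$ vanish. On each of them $|w_j|\le R$ for a bounded $R$. Put $M=R\cdot R!$. If $s'-s\ge2M$, then by~\eqref{eq:bundle} some of the subsums add up to a vector $z$ with $w_j(z)=M$. The solutions $x+z$ and $x'-z$ show that
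\[ \phi(s+M)+\phi(s'-M)\le\phi(s)+\phi(s'). \]
So $\phi$ is convex on $b_j+M\Z$, and for integer costs
\[ \phi(b_j)=\sup_{p\in\Z}\ \min_{s\in b_j+M\Z}\bigl(\phi(s)+p(s-b_j)/M\bigr). \]
The minimum is an instance of $Q(j-1,G\times\Z_M)$ and is concave in $p$. If $U$ bounds the absolute cost on the box, binary search over $|p|\le2U+1$ finds $\phi(b_j)$; a value above $U$ means infeasibility. A solution is found by repeatedly halving the box.
\end{proof}

Now let $A$ be TU, and let the $k$ rows of $W$ be at most $\Delta$ in absolute value on the circuits of $\ker A$. Let $\phi(t)$ be the minimum of a linear function of $(z,t)$ subject to
\begin{equation}\label{eq:param}
Az+Bt=b,\qquad Wz+Ct=b',\qquad \gamma(z,t)=r,
\end{equation}
where $z$ is integral and lies in a possibly unbounded box.

\begin{LEM}\label{lem:columns}
If $\phi$ is finite on $\Z^k$, there is a bounded $M$ such that $\phi$ agrees with a convex function on each coset of $M\Z^k$.
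\end{LEM}

\begin{proof}
We first prove convexity along lines. Let $z,z'$ be optimal for $t$ and $t'=t+Nv$, where $v\in\Z^k$, and put $y=z'-z$. By the integer decomposition property of TU systems~\cite{Sch}, $y$ is a sum of $N$ integer vectors $y_i$ with $Ay_i+Bv=0$ and $\lfloor y/N\rfloor\le y_i\le\lceil y/N\rceil$. The deviations $d_i=Wy_i+Cv$ sum to $0$. Choose the $y_i$ to minimize $\sum\|d_i\|^2$.

Write $y_i-y_j$ as a conformal sum of circuits. Some subsum $s$ satisfies $\|Ws-(d_i-d_j)/2\|_\infty\le k\Delta$: take a vertex of the set of multipliers in $[0,1]$ that give equality, and round its at most $k$ fractional entries. We could replace $y_i,y_j$ by $y_i-s,y_j+s$. By minimality $d_i-d_j$ is bounded, and hence so is every $d_i$.

The pairs $(d_i,\gamma(y_i,v))$ therefore split into zero-sum groups of size at most a bounded $R$. Put $M_0=R\cdot R!$ and suppose $N=DM_0$. By~\eqref{eq:bundle}, the groups can be merged into $D$ zero-sum groups of size $M_0$. Adding the $j$ cheapest to $z$ gives a solution for $t+jM_0v$ of cost at most $(1-j/D)\phi(t)+(j/D)\phi(t')$. Thus $\phi$ is convex along lines within cosets of $M_0\Z^k$.

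Next, every lattice point $t$ of a lattice polytope that is not a vertex is a convex combination of other lattice points of the polytope, with common denominator at most a bounded $V$. To see this, take a lattice simplex in the polytope, with vertices other than $t$, that contains $t$ and has the fewest lattice points. Then $t$ is in its relative interior. It has no further lattice point besides its vertices, since we could subdivide there. Now apply Proposition~\ref{pro:hensley}.

Put $M=M_0\cdot V!$ and use a coset of $M\Z^k$ as the lattice. The partial averages of such a combination lie in one coset of $M_0\Z^k$. So Jensen's inequality holds for it, by convexity along lines. Suppose Jensen's inequality fails at a lattice point of some lattice simplex. Subtract from $\phi$ the affine function that agrees with it at the vertices. Among the lattice points of the simplex that maximize the difference, take an extreme one. It is not a vertex, and its bounded combination must consist of maximizers. This is a contradiction.
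\end{proof}

\subsection{Reducing to a Single Star}\label{sub:star}

It remains to solve $Q(0,G)$. Translate an optimum of the problem without the residue condition to $0$. Every conformal summand of a solution then has nonnegative cost, so some optimum is a sum of fewer than $m$ circuits. We may thus intersect the box with $[-m,m]^E$. Boundaries now take polynomially many values. We also perturb the cost $c$ lexicographically so that distinct vectors in the box have distinct costs.

Root the tree of Proposition~\ref{pro:seymour}. For each subtree, boundary and residue, we compute the cheapest vector, working upwards. This is a problem on a star in which the boundary of the parent block is prescribed. Let $x^*$ be its optimum. We can \emph{fix} a block by guessing its boundary and residue in $x^*$ and looking up its vector. The parent block counts as fixed, and blocks that are not fixed are \emph{free}.

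A \emph{move} of $\lambda$ is a vector $v\in L_\lambda$ such that $x^*_\lambda+v$ lies in the box. It is \emph{internal} if $\partial v=0$. The block is \emph{settled} if it has no internal move of negative cost, so that $x^*_\lambda$ is the cheapest vector with its boundary. A \emph{formal move} is a multiset of moves of free blocks, each with a unit boundary, whose sum lies in the star and has boundary $0$ or a unit in every block. Adding this sum to $x^*$ may leave the box.

\begin{LEM}\label{lem:formal}
After fixing a bounded number of suitable blocks, all free blocks are settled, and no formal move has negative cost and residue $0$.
\end{LEM}

\begin{proof}
Fewer than $m$ blocks are unsettled, since otherwise some of their improving internal moves would have total residue $0$. Fix them. For each $g\in G$, also fix the $m$ settled blocks that have the cheapest internal moves of residue $g$, or all blocks with such a move if there are fewer. Call these blocks \emph{reserved}.

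Suppose a formal move has at least two unit moves in one block. Then two of them, $v$ and $v'$, have boundaries $a\to b$ and $b\to c$, where possibly $c=a$. By~\eqref{eq:part}, $v-v'$ has a conformal summand $s$ with boundary $a\to b$. Replace $v,v'$ by the moves $v-s$ and $v'+s$, the first of which is internal. Repeating this leaves at most one unit move per block, together with internal moves of nonnegative cost.

Fewer than $m$ of the internal moves have the same total residue as all of them. Replace these by internal moves of distinct reserved blocks, with the same residues and no greater costs, and drop the others. The result can be added to $x^*$. It has the same residue as the formal move and no greater cost, so the claim follows from the optimality of $x^*$.
\end{proof}

From now on these blocks are fixed. If at most ten blocks have terminals, we guess their boundaries and are done.

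\subsection{Potential Stars}

\begin{LEM}\label{lem:hit}
Let $f:2^E\to\mathbb{R}\cup\{\infty\}$ be submodular with $f(\emptyset)=0$. If every set of negative value has nonzero residue, then a set of bounded size meets all sets of negative value.
\end{LEM}

We need two lemmas on a submodular function $g:2^F\to[0,\infty]$. Note that both $g(X\cup X')$ and $g(X\cap X')$ are at most $g(X)+g(X')$.

\begin{LEM}\label{lem:guard}
Let $B\subseteq U\subseteq F$ and $\gamma(U\setminus B)\ne0$. There is $y\in U\setminus B$, called a \emph{guard}, such that for every $X$ of finite value with $B\subseteq X\subseteq U-y$ there is $T$ with
\[ X\subseteq T\subseteq U,\qquad \gamma(U\setminus T)\ne0,\qquad g(T)\le2g(X). \]
\end{LEM}

\begin{proof}
Otherwise every $y$ has a counterexample $X_y$. Choose one of maximum value $\rho(y)$, and let $X'_y$ minimize $g$ between $X_y$ and $U-y$. Draw an arc from $y$ to each $u\in U\setminus X'_y$. Since $X_y$ is also a counterexample for $u$, we have $\rho(u)\ge\rho(y)$.

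Fix $y$ and start with $A=X'_y$. While some $u\in U\setminus A$ has $A\not\subseteq X'_u$, replace $A$ by $A\cap X'_u$. We claim that $g(A)\le\rho(y)$ and $\gamma(U\setminus A)=0$ throughout. The set $A\cup X'_u$ avoids $u$, so its value is at least $g(X'_u)$, and therefore $g(A\cap X'_u)\le g(A)$. Its value is also at most $\rho(y)+\rho(u)\le2\rho(u)$. Hence the complements of $A\cup X'_u$ and of $X'_u$ in $U$ have residue $0$, and so does that of $A\cap X'_u$.

At the end, $U\setminus A$ is the set reachable from $y$. So all reachability sets have residue $0$. By induction the same holds for all strong components, which contradicts $\gamma(U\setminus B)\ne0$.
\end{proof}

\begin{LEM}\label{lem:cube}
For every $q$ there is $C_q\ge1$ with the following property. Let $\gamma_1,\dots,\gamma_q$ be labelings of $F$ by abelian groups, and let $\theta\ge g(\emptyset)$. Suppose that for no $i$ can the sets $X$ with $g(X)\le\theta$ and $\gamma_i(X)\ne0$ be met by fewer than $q$ elements. Then there are disjoint sets $B,\alpha_1,\dots,\alpha_q$ with $\gamma_i(\alpha_i)\ne0$ and $g(B),g(B\cup\alpha_i)\le C_q\theta$.
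\end{LEM}

\begin{proof}
Call such a family a \emph{cube} with base $B$ and directions $\alpha_i$. For $q=1$ take $B=\emptyset$. For $q>1$, consider all cubes with constant $C_{q-1}$ for any $q-1$ of the labelings. Put $\theta'=qC_{q-1}\theta$. A set $X$ with $g(X)\le\theta'$ \emph{covers} a direction $\alpha$ with labeling $\gamma_i$ if
\[ \gamma_i\bigl((\alpha\cap S)\setminus(X\cup T)\bigr)=0\quad\text{whenever } g(S),g(T)\le6q\theta'. \]
Choose a direction $\alpha$, with base $B$ and labeling $\gamma_i$, whose family of covering sets is maximal. Let $y$ be a guard for $B\subseteq B\cup\alpha$ and $\gamma_i$. By induction, $F-y$ contains a cube $(B',\beta_j)$ for the labelings $j\ne i$. Let $U'$ be its union, so $g(U')\le\theta'$. The guard gives $T\supseteq B\cup(U'\cap\alpha)$ with $g(T)\le6\theta'$ and $\gamma_i(\alpha\setminus T)\ne0$.

Thus $U'$ covers every $\beta_j$ but not $\alpha$. By maximality, for each $j$ some $X_j$ covers $\alpha$ but not $\beta_j$. Let $S_j,T_j$ witness the latter, and put
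\begin{align*}
U_i&=(B\cup\alpha)\cap\textstyle\bigcap_jX_j, & L_i&=T,\\
U_j&=(B'\cup\beta_j)\cap S_j, & L_j&=B'\cup X_j\cup T_j\qquad(j\ne i).
\end{align*}
Each $U_h\setminus L_h$ has nonzero $\gamma_h$-residue. For $h=i$ this follows by intersecting with the covering sets $X_j$ one at a time. Each $U_h$ is disjoint from the other differences. So these differences are the directions of a cube with base $\bigcup_h(U_h\cap L_h)$, and subadditivity bounds its constant.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hit}]
Let $Z$ be a smallest set meeting all negative sets, and let $F=E\setminus Z$. After adding a small constant to the values of nonempty sets, $f$ is positive on the nonempty subsets of $F$.

\begin{CLM}\label{clm:levels}
There are subgroups $0=H_0<\dots<H_r$, sets $\emptyset=B_0\subseteq\dots\subseteq B_r\subseteq F$, positive numbers $\theta_1,\dots,\theta_r$ and $\theta_{r+1}=\infty$, a bounded $C$, and a set $Y\subseteq F$ of bounded size such that, with $\Theta_0=0$ and $\Theta_j=\max_{i\le j}\theta_i$:
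\begin{itemize}
\item[(a)] $\gamma(B_j)\in H_j$ and $f(B_j)\le C\Theta_j$.
\item[(b)] If $X\subseteq F\setminus Y$ and $f(B_j\cup X)<\theta_{j+1}$, then $\gamma(B_j\cup X)\in H_j$.
\item[(c)] If $D\supseteq B_j$ has finite value and $D\setminus B_j$ avoids $Y$, then for each $h\in H_j$ some set has residue $\gamma(D)+h$ and value at most $f(D)+C\Theta_j$.
\end{itemize}
\end{CLM}

\begin{proof}
Suppose we have $H_j$, $B_j$ and a bounded set $Y_j$ disjoint from $B_j$ such that (a) holds and (c) holds with $Y_j$. We work on $F\setminus(B_j\cup Y_j)$ with $g(X)=f(B_j\cup X)$. Let $q$ be a sufficiently large constant, $k_{m+1}=0$ and $k_s=q+mk_{s+1}$.

Let $\theta_{j+1}$ be the least number such that the sets of value at most $\theta_{j+1}$ and residue outside $H_j$ cannot be met by $mk_0$ elements, or $\infty$ if there is none. Those of smaller value can be met by $mk_0$ elements. Putting these elements into $Y$ gives (b). If $\theta_{j+1}=\infty$, add $Y_j$ to $Y$ and stop.

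Otherwise put $\theta=\max(\theta_{j+1},g(\emptyset))$. A residue is \emph{$s$-robust} if the sets with this residue and value at most $C_q^s\theta$ cannot be met by $k_s$ elements. The set of $s$-robust residues grows with $s$, so it is the same for some $s\le m$ and $s+1$. Let $H_{j+1}$ be generated by it and $H_j$. Some residue outside $H_j$ is $0$-robust, so $H_{j+1}>H_j$. Delete at most $mk_{s+1}$ elements so that all remaining sets of value at most $C_q^{s+1}\theta$ have a robust residue.

Apply Lemma~\ref{lem:cube} to the rest, with threshold $C_q^s\theta$. As labelings use $\gamma$ modulo $J$, for every subgroup $J\supseteq H_j$ that does not contain $H_{j+1}$, each repeated more than $2m^22^m$ times. Let $B_{j+1}$ be the union of $B_j$ and the base. Then (a) holds. Obtain $Y_{j+1}$ from $Y_j$ by adding a guard for each direction and its labeling.

For (c), let $D\supseteq B_{j+1}$ avoid $Y_{j+1}$. Put $U_i=B_{j+1}\cup\alpha_i$, $x_i=f(D\cap U_i)$ and
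\[ A_i=\{\gamma(U_i\setminus T): D\cap U_i\subseteq T\subseteq U_i,\ f(T)\le2x_i\}. \]
Group the directions by the pair $(A_i,\gamma(\alpha_i\setminus D))$. Keep exactly $2m$ directions of each group that has that many. Every $J$ has a direction in such a group, and its guard gives $A_i\not\subseteq J$. So the kept $A_i$ and $H_j$ generate a group containing $H_{j+1}$. Hence $-h$ is, modulo $H_j$, a sum of fewer than $m$ of their elements.

Realize these elements by sets $T$ on the directions with the smallest $x_i$ in their groups. Add these sets to $D$, and add $U_i$ for all other kept directions. The residue changes by $h$ modulo $H_j$, because each $\gamma(\alpha_i\setminus D)$ occurs $2m$ times. By submodularity, adding a set $T$ raises the value by at most $x_i$, and adding $U_i$ raises it by at most $O(\Theta_{j+1})-x_i$. The total increase is thus $O(\Theta_{j+1})$. The new set avoids $Y_j$, so (c) for $j$ finishes the argument.
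\end{proof}

Suppose $Z$ is large, and split off many parts of size $|Y|+1$. Replacing one part by $Y$ does not give a set meeting all negative sets. So we obtain many negative sets that avoid $Y$ and whose pairwise intersections lie in $F$.

Fix constants $m\ll n_1\ll\dots\ll n_{r+1}$. By downward induction we find $n_j$ of these sets whose pairwise intersections have value below $\Theta_j/(4n_j^2)$. This is trivial for $j=r+1$. If $\Theta_{j+1}\le2C\Theta_j$, the step from $j+1$ to $j$ is immediate.

Otherwise $\theta_{j+1}=\Theta_{j+1}>2f(B_j)$. By (b), the union of $B_j$ with any pairwise intersections in the current family has residue in $H_j$. So $A\mapsto\gamma(B_j\cup A)$ is additive modulo $H_j$ on unions of disjoint subfamilies. Consequently:
\begin{equation}\label{eq:batch}
\text{among any $m$ disjoint subfamilies, some have a union $A$ with $\gamma(B_j\cup A)\in H_j$.}
\end{equation}
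A pair violating the bound for $j$ has a union of value below $-\Theta_j/(4n_j^2)$. If there were $m\lceil8Cn_j^2\rceil$ disjoint such pairs, \eqref{eq:batch} would give $A$ with $f(A)<-2C\Theta_j$. By (a) and (c) there would be a negative set of residue $0$. So we can discard a maximal collection of disjoint violating pairs, which completes the step.

Finally, \eqref{eq:batch} holds for $j=0$ and gives a negative set of residue $0$, a contradiction.
\end{proof}

\begin{LEM}\label{lem:potential}
In a potential star, $x^*$ can be found in polynomial time.
\end{LEM}

\begin{proof}
For a free block $\lambda$ and $\emptyset\ne S\subsetneq V_\lambda$, let $p_\lambda(S)$ be the cheapest move with the boundary induced by $1_S$. For each free block with at least two terminals, extend $V$ by an element $o$ and by elements $o_a$ for $a\in V_\lambda$. To a subset $D$ of the extended set associate, for each such block and each terminal $a$,
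\[ 1_D(a)-1_D(o_a)\text{ copies of }p_\lambda(\{a\}),\qquad 1_D(o)-1_D(o_a)\text{ copies of }p_\lambda(V_\lambda-a). \]
Their total boundary is the one induced by $1_D$. Call $D$ admissible if all multiplicities are nonnegative, moves that do not exist have multiplicity $0$, and $D$ does not split the terminals of a fixed block. Admissible sets are closed under union and intersection. They give formal moves whose cost and residue are additive in $D$. By Lemmas~\ref{lem:formal} and~\ref{lem:hit}, a bounded set meets all admissible sets of negative cost.

A subset $D$ of $V$ has an extension that uses just the move $p_\lambda(D\cap V_\lambda)$ in each block it splits, and that contains new elements only for blocks it meets. Replace the new elements of the bounded set by the terminals of their blocks, and repeat the argument for $-1_D$. We obtain a bounded $Z\subseteq V$ such that no choice of moves with potential $\pm1_D$ has negative cost when $D\cap Z=\emptyset$.

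The optimum $x^*$ has a potential with polynomially bounded entries. Guess it on $Z$, and compute the cheapest vector $x'$ with these potentials, ignoring the residue. Let $d$ be a potential of $x'-x^*$ that vanishes on $Z$ and has minimum $\ell_1$-norm. If $d=0$, then $x'=x^*$ because the free blocks are settled. Otherwise assume by symmetry that $\max d>0$, and let $D$ be the set where the maximum is attained. By~\eqref{eq:part}, $x'-x^*$ has a conformal summand $s$ with potential $1_D$. The choice of $d$ gives $s\ne0$. Since $x'-s$ competes with $x'$, we get $c(s)<0$, contrary to the choice of $Z$.
\end{proof}

\subsection{Negative Cycles}

For flow stars we use the following fractional counterpart of Lemma~\ref{lem:hit}.

\begin{LEM}\label{lem:frac}
Suppose a digraph with arc costs and labels has no family of disjoint cycles with negative total cost and residue $0$. Then there are nonnegative vertex weights of bounded total such that every negative cycle has weight at least $1$.
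\end{LEM}

Replace each vertex by a binary in-tree, an arc and a binary out-tree. We may then assume that there are no loops and that all degrees are at most $3$. Arc-disjoint cycles are now vertex-disjoint, and it suffices to find weights on arcs.

If the weights do not exist, we will build a cheap subgraph that can correct residues. The use of a wall tied to a well-linked set, and of paths in a covering digraph, follows~\cite{KKKX}.

A wall of order $2N$ has a \emph{web} of $N$ pairwise intersecting closed walks with constant congestion. The $i$-th walk leaves ring $i$ on spoke $4i-3$, traverses spokes $4i-2$ and $4i-1$, returns on spoke $4i$, and goes at least once around ring $i$. It changes spokes on the two extreme rings. Any $n$ of these walks cover a subwall of order $n$.

An \emph{absorber} of height $j$ consists of subgroups $H_0<\dots<H_j$ and closed walks of levels $0,\dots,j$, called \emph{tours}. The tours have bounded congestion, and each meets all tours of level $0$. Let $\cA_i$ be the union of the tours of level at most $i$. We require the following.
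\begin{itemize}
\item The tours of level $0$ are at least half of the web of a wall of order $2N$. This wall and all its subwalls of order at least $\sqrt N$ have group $H_0$.
\item Each tour of level $i\ge1$ has an arc, its \emph{ear}, that is traversed only once by the tours of level at most $i$. Deleting these ears from $\cA_i$ leaves an $H_{i-1}$-balanced digraph $\cB_i$. All tours of level $i$ have the same residue modulo $H_{i-1}$, and it generates $H_i/H_{i-1}$.
\end{itemize}
In particular, $\cA_i$ is $H_i$-balanced.

Call a family $\cW$ of pairwise intersecting closed walks \emph{$t$-wide} if no $2t$ arcs meet all of them. A walk is \emph{central} if it meets every member of $\cW$.

\begin{LEM}\label{lem:local}
Let $\phi$ be a flow of size $t$ in a digraph $\Gamma$.
\begin{itemize}
\item[(i)] For every subgraph $\cB$ there is a flow $\phi'$ with the same boundary such that, for each $t$-wide $\cW$ in $\cB$, there are a vertex set $Y$ and a set $Z$ of at most $2t$ arcs with two properties. The arcs of $\phi'$ inside $Y$ form a flow of size $t$ in $\cB$. Every central closed walk in $(\cB\cup\phi')-Z$ lies inside $Y$.
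\item[(ii)] For each $t$-wide $\cW$ in $\Gamma$ there are a strong component $S$ of the residual digraph and a set $Z$ of at most $4t$ arcs such that every central walk in $\Gamma-Z$ starts at a vertex that reaches $S$, and ends at a vertex reached from $S$, in the residual digraph.
\end{itemize}
\end{LEM}

\begin{proof}
Consider a chain $\emptyset=X_0\subseteq\dots\subseteq X_n=V$ of sets, each left by at most $t$ arcs. Let $X_i$ be the first that contains a member of $\cW$, and let $Z$ consist of the arcs leaving $X_{i-1}$ or $X_i$. A member avoiding $Z$ is disjoint from $X_{i-1}$. So every central closed walk avoiding $Z$ lies in $X_i\setminus X_{i-1}$.

(i) Let $\phi'$ use the fewest arcs outside $\cB$, and take an optimal dual potential. It does not decrease along arcs of $\phi'$, increases along those outside $\cB$, and does not increase along unused arcs of $\cB$. Apply the observation to its sublevel sets in $\cB\cup\phi'$.

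(ii) A set left by no residual arc is left by at most $t$ arcs of $\Gamma$. Apply the observation to a topological order of the residual strong components to get $S$. Add to $Z$ the arcs of $\Gamma$ that leave the set reached from $S$ or the set not reaching $S$. Every central walk meets $S$, and the claim follows.
\end{proof}

\begin{LEM}\label{lem:absorb}
Suppose every level of an absorber has sufficiently many tours in terms of $t$. Let $\Gamma\subseteq\cA_i$ contain all but $t$ tours of level at most $i$, and let $\phi$ be a flow of size $t$ in $\Gamma$. For each $h\in H_i$, some flow in $\Gamma$ has the same boundary and residue $\gamma(\phi)+h$.
\end{LEM}

\begin{proof}
All flows in $\Gamma$ with this boundary have the same residue modulo $H_i$, so we may reroute $\phi$ first. We use induction on $i$.

For $i=0$, take $m^2$ disjoint subwalls of order $\Omega(N)$ in $\Gamma$, and apply Lemma~\ref{lem:local}(i) with their union as $\cB$. In each subwall, apply (ii) to the part inside its set $Y$, using its own web. This gives a residual strong component that contains the vertices of all but $O(t)$ web walks, and hence a subwall of order at least $\sqrt N$. So in each subwall the residual cycles generate $H_0$. Call a residue popular if it occurs on such cycles in at least $m$ subwalls. Some subwall has only popular residues. Hence every element of $H_0$ is a sum of fewer than $m$ popular residues, and we realize these in distinct subwalls.

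For $i\ge1$, let $\cB=\cB_i\cap\Gamma$, and let $\cW$ consist of the tours of level $0$ in $\Gamma$. Apply (i). No ear inside $Y$ is used, so the flow uses $O(t)$ ears, and its part in $\cB$ has size $O(t)$. Apply (ii) to this part. Some unused ear has its tour in $\Gamma-Z$, so a residual path in $\cB$ leads from its head to its tail. Adding the ear and this path changes the residue by the generator of $H_i/H_{i-1}$. After fewer than $m$ such steps the residue is correct modulo $H_{i-1}$.

Now apply (i) to the part of the flow in $\cB$ and the subgraph $\cA_{i-1}\cap\Gamma$. The residue modulo $H_{i-1}$ does not change. The new set $Y$ contains all but $O(t)$ tours of lower level, so the induction hypothesis applies inside $Y$.
\end{proof}

\begin{LEM}\label{lem:grow}
Consider an absorber of height $j$ with at most $2N$ tours, at least $3N/4$ of them of level $0$. Suppose there are $M\le N/4$ closed walks of bounded congestion, each containing a tour of level $0$ and having a residue outside $H_j$. Then we obtain an absorber of height $j+1$ by deleting at most $M$ tours and adding $\Omega(M)$ tours of level $j+1$, using only arcs of the old tours and the given walks.
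\end{LEM}

\begin{proof}
Let $\omega$ be a gauge of $\cA_j$ modulo $H_j$. A \emph{probe} is a walk with one end, its \emph{root}, on a tour of level $0$, its \emph{anchor}. Propagating $\omega$ from the root along the labels gives a value in $G/H_j$ to each occurrence of a vertex on the probe. For each tour and each possible anchor, the \emph{rotation} starts at a common vertex and goes once around the tour. Its values agree with $\omega$. A \emph{conflict} is a pair of occurrences of one vertex with different values, on probes or rotations. Its two \emph{stems} are the parts from the roots up to, but excluding, these occurrences.

\begin{CLM}\label{clm:conflict}
Take at most $2M$ probes, boundedly many per anchor, and a set of \emph{declared} conflicts. Suppose $\Omega(M)$ declared conflicts lie on pairwise disjoint sets of probes and involve no rotation. Then we can delete at most $M/2$ tours and select $\Omega(M)$ declared conflicts with these properties. Different selected conflicts use different probes, tours and anchors, and their anchors survive. No declared conflict has both occurrences in the selected stems and in one suitably chosen rotation of each surviving tour.
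\end{CLM}

\begin{proof}
Let there be $N'\ge N/2$ anchors, each with at most $a$ probes. Apply Proposition~\ref{pro:scarf} with the declared conflicts as edges. Probes have capacity $1$, rotations have capacity $4a/N'$, and each prefers conflicts nearer to its root. A conflict within one probe counts at the occurrence farther from the root. The total weight $w$ is $\Omega(M)$. It is at most $2M$, since every conflict involves a probe.

Delete the tours all of whose rotations are saturated. There are at most $M/2$ of them; say $s$ are anchors. Call a conflict good if its anchors survive. The other conflicts have weight at most $sa+s\cdot2N\cdot4a/N'\le17sa$. On the other hand, the rotations of the $s$ deleted anchors that have surviving anchors carry weight at least $2sa$, and at least $sa$ of this is good. So the good conflicts have weight at least $w/18$. Each probe, tour and anchor carries bounded weight, so we can greedily select $\Omega(M)$ good conflicts of positive weight as required.

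For each surviving tour choose an unsaturated rotation. A conflict lying entirely in these rotations and the selected stems would violate Proposition~\ref{pro:scarf}: at each of its walks, either the walk is unsaturated or it prefers this conflict to a selected one.
\end{proof}

First use the given closed walks as probes, rooted at their starts, and declare all conflicts. Each probe conflicts with itself, so the claim applies. Each selected conflict consists of two walks, its \emph{arrivals}, that reach a vertex with different values.

Follow the probe of each selected conflict from that vertex to a surviving anchor, a different one for each conflict. These walks have bounded congestion. By Menger's theorem their union contains $\Omega(M)$ disjoint paths $Q$ from conflict vertices to distinct anchors. Root each $Q$ at its end. At its first vertex it disagrees with one of the two arrivals. Apply the claim again to these paths and arrivals, declaring the conflicts that involve a path $Q$.

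The stems now selected and the surviving tours have no conflict at all, because undeclared conflicts were excluded in the first round. Their values thus define a gauge. Since the paths $Q$ are disjoint, each selected conflict joins a walk from an anchor to a vertex $v$ with a path from $v$ to an anchor. Close it up through both anchors, going fully around them. The resulting tour has a residue outside $H_j$. All its arcs agree with the gauge, except possibly the two at this occurrence of $v$.

Keep $\Omega(M)$ of the new tours with equal residues modulo $H_j$ and with vertices $v$ at pairwise undirected distance at least $3$. If $v$ has another occurrence in a remaining tour, that occurrence shares one of the two arcs, as $v$ has degree at most $3$. Otherwise define the gauge at $v$ to agree with the entering arc. In both cases exactly one arc disagrees, and it is the ear. The congestion has grown by a bounded factor.
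\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:frac}]
If the weights do not exist, LP duality gives a probability distribution on a family of negative cycles in which each arc has probability at most a small constant $\varepsilon$. We find a subfamily of probability $\Omega(1)$ whose union has a smaller group, or that has fewer pairwise disjoint members. There are no $m$ disjoint negative cycles, so this cannot be repeated $2m$ times. For small $\varepsilon$ this is a contradiction. We use constants
\[ 1\ll M_m\ll\dots\ll M_1\ll w\ll n\ll1/\varepsilon. \]

Restrict the digraph to the union of the family, and let $H$ be its group. Let $f$ be a minimum-cost union of disjoint negative cycles, of cost $-\delta$. It has fewer than $m$ cycles. After adjusting the costs by a potential, all arcs of its residual digraph $\Gamma$ have nonnegative cost, and the reversed arcs cost $\delta$ in total. For a random cycle $K$, the expected cost of $K\setminus f$ is at most $\varepsilon\delta$.

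Let $l$ be $0$ on reversed arcs, and the cost divided by $\varepsilon^{1/3}\delta$ on the others. Put $l_1=\varepsilon^{-1/3}l$. Suppose $\phi:V\to[0,1]$ increases by at most $l_1+\mu$ along each arc of $\Gamma$, where $\mu\ge0$ has total $M$. Its \emph{variation} on $f$, the sum of its absolute changes, is at most $2M$. Hence
\begin{equation}\label{eq:var}
\text{the expected variation of $\phi$ on $K$ is at most } 2\varepsilon^{1/3}+6M\varepsilon.
\end{equation}

\emph{Finding a wall.} Every negative cycle meets $f$, so one cycle of $f$ is met with probability at least $1/m$. Cut its reversal into consecutive paths $I_1,\dots,I_{2n}$, each met with probability at least $1/(4mn)$. Apply Lemma~\ref{lem:menger} to each ordered pair of them, with $l_1$ and $M=3n$. If it yields $\mu$, the distance from the first path, truncated at $1$, is $0$ on that path and $1$ on the second. By~\eqref{eq:var} we get two vertex-disjoint subfamilies, each of probability at least $1/(8mn)$. Each has fewer disjoint members, and we are done.

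Otherwise let $U$ be the union of the reversed cycle and all paths found. Then $l(U)\le1$, and $U$ costs at most $2\delta$. The set $R$ of first vertices of $I_2,I_4,\dots,I_{2n}$ is well-linked in $U$. Indeed, given two subsets of size $s$, fewer than $s$ vertices miss the path starting at some source, the path leading into some target, and one of the $3n$ paths between these two. Proposition~\ref{pro:wall} gives a wall of order $w$ in $U$.

One of eight disjoint subwalls costs at most $\delta/4$. While the current subwall, of order $2N$, has a subwall of order at least $\sqrt N$ with a smaller group, pass to such a subwall, of even order. After at most $\log_2m$ steps we have an absorber of height $0$ with $N\gg M_1$.

\emph{Growing the absorber.} Given height $j$, let $\omega$ be a gauge modulo $H_j$. Pick a vertex $v_i$ on the ring of each tour of level $0$. Form the covering digraph of $\Gamma$ on $V\times G/H_j$, with arcs from $(u,g)$ to $(v,g+\gamma(uv))$. Add a source with arcs to all $(v_i,\omega(v_i))$, and a sink with arcs from all $(v_i,g)$ with $g\ne\omega(v_i)$. The added arcs have length $0$. Apply Lemma~\ref{lem:menger} with $l$ and $M=8m^2M_{j+1}$.

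If we get paths, their projections use each arc at most $m$ times. So the $M_{j+1}$ cheapest of them cost at most $\delta/(4m)$ in total. Close them up through the tours at their ends and apply Lemma~\ref{lem:grow}. Every level keeps most of its tours, and the absorber always costs less than $\delta$. If we reached $H_j=H$, Lemma~\ref{lem:absorb} would give a circulation in $\Gamma$ of residue $-\gamma(f)$ and cost less than $\delta$. Adding it to $f$ would contradict the hypothesis. So for some $H_j<H$ we get weights $\mu$.

\emph{Shrinking the group.} Project $\mu$ to $\Gamma$. Let $R_0$ consist of those $v_i$ whose source and sink arcs have weight below $1/8$; at most $8M$ are excluded. Every walk between vertices of $R_0$ of $(l+\mu)$-length below $3/4$ has the residue predicted by $\omega$. Let $\phi$ and $\psi$ be the $(l+\mu)$-distances from and to $R_0$, truncated at $1$. Propagating $\omega$ along shortest paths shows that the arcs with $l+\mu\le1/8$ and with $\phi,\psi\le1/8$ at both ends form an $H_j$-balanced digraph.

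By averaging, some set $X=\{\phi\le s\}$ with $s<1/16$ is left by at most $z=16(1+M)$ arcs of $U$. It contains $R_0$, hence a whole ring, and hence $w$ nails. By Proposition~\ref{pro:wall} it contains $w-z$ vertices of $R$, and so one of the paths $I_i$. It therefore meets every $I_i$ and contains all but $2z$ of them. The same argument applies to $\psi$. So $\phi,\psi\le1/16$ on some $I_i$.

The expected $(l+\mu)$-weight of the residual arcs corresponding to $K$ is at most $\varepsilon^{2/3}+M\varepsilon$. Together with~\eqref{eq:var} for $\phi$ and $1-\psi$, this shows that with probability at least $1/(8mn)$ all these arcs lie in the balanced digraph. The union of such cycles has a group contained in $H_j$.
\end{proof}

\subsection{Flow Stars}

Let $\Gamma^*$ be the digraph on $V$ that has, for each free block and each unit $a\to b$, an arc for the cheapest move with that boundary, if one exists.

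Form a second digraph on the pairs $(\lambda,a)$ with $a\in V_\lambda$. It contains these moves as arcs within blocks, and arcs of cost and label $0$ between all pairs with the same terminal. Its families of disjoint cycles give formal moves, and every cycle of $\Gamma^*$ lifts to it. Lemmas~\ref{lem:formal} and~\ref{lem:frac} thus give weights $\mu\ge0$ on the arcs of $\Gamma^*$, of bounded total, such that
\begin{equation}\label{eq:mu}
\text{every closed walk of negative cost in $\Gamma^*$ has $\mu$-length at least $1$.}
\end{equation}
We call $\mu$ the \emph{mass}. The algorithm does not know it; it only measures progress.

A \emph{subproblem} consists of a set $V'\subseteq V$ and some free blocks with at least two terminals in $V'$. We are given the boundary of $x^*$ at their terminals outside $V'$, and the sum of their boundaries at each vertex of $V'$. We restrict $\Gamma^*$ to these blocks and vertices. A block with a terminal outside $V'$ is treated as a block with two terminals, which~\eqref{eq:part} permits.

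Let $x^0$ be the optimum of the subproblem without the residue condition, and let $y=x^*-x^0$. By LP duality, we can add to $c$ a linear function that is constant on the subproblem so that $x^0$ minimizes the cost of each coordinate over the box. Costs of closed walks in $\Gamma^*$ do not change.

Decompose each $y_\lambda$ conformally into pieces. They have nonnegative costs, and their boundaries are units because the blocks are settled. As arcs they form a union of cycles. There are fewer than $m$ cycles, since otherwise some with total residue $0$ could be removed from $x^*$. The reverse of a piece $e$ is an arc of $\Gamma^*$ of cost at most $-c(e)$. So $y=0$ if $\Gamma^*$ has no negative cycle.

\begin{LEM}\label{lem:cut}
There is a constant $\eta>0$ with the following property. If $y\ne0$ and all arcs have mass below $\eta$, we can compute in polynomial time a family of subsets of $V'$ that contains a set $X$ such that:
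\begin{itemize}
\item[(a)] boundedly many pieces of $y$ cross between $X$ and $V'\setminus X$;
\item[(b)] the arcs inside $X$ have mass at least $\eta$;
\item[(c)] either the other arcs have mass at least $\eta$, or every negative cycle inside $X$ uses a block with a crossing piece.
\end{itemize}
\end{LEM}

\begin{proof}
Put $W_\lambda=c(y_\lambda)$ and $\Theta=\sum W_\lambda$. Let $\Gamma^0$ be defined like $\Gamma^*$, but at $x^0$. The algorithm knows $\Gamma^0$, and its costs $\ell$ are nonnegative. A piece $e$ of $y$ gives an arc of $\Gamma^0$ with $\ell\le c(e)$. Within one block, the two digraphs are related as follows.
\begin{itemize}
\item[(E1)] An arc of $\Gamma^0$ of cost $\ell$ can be replaced by a path of at most two steps, each a piece of $y$ or an arc of $\Gamma^*$ of cost at most $\ell$.
\item[(E2)] An arc of $\Gamma^*$ of cost $c$ can be replaced by a path of at most two steps, each a reversed piece of $y$ or an arc of $\Gamma^0$ of cost at most $W_\lambda+c$.
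\end{itemize}
To see this, let $z$ be the move of the arc. Decompose $z-y_\lambda$ for (E1), or $y_\lambda+z$ for (E2), into pieces. Together with the pieces of $y_\lambda$ or $-y_\lambda$, respectively, they have the unit boundary of $z$, and so they contain the path. The cost bounds hold coordinatewise.

\emph{Choosing a scale.} Let $d_\rho$ be the distance in $\Gamma^*$ for the arc lengths $c^+/\rho+\mu$, where $c^+=\max(c,0)$. Cut the cycles of $y$ into a bounded number $\sigma$ of \emph{segments} whose reversals have mass at most $1/4$. Put $r=1/(10\sigma)$. If $u$ precedes $v$ on a segment and $d_\rho(u,v)\le2r$, then by~\eqref{eq:mu} the pieces between them cost at most $2r\rho$.

Choose a negative cycle $K$ that minimizes $\rho_0=\sum W_\lambda$, summed over the blocks it uses. It has at most three arcs per block, each of cost at least $-W_\lambda$. So $c^+(K)\le3\rho_0$ and $0<\rho_0\le\Theta$. Since $\mu(K)\ge1$, averaging gives a subpath of $K$ of $d_{\rho_0}$-length at most $r/100$ that consists of four consecutive paths $P_1,\dots,P_4$, each of mass $\Omega(1)$. Let $v_i$ be the last vertex of $P_i$, and put
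\[ g(\rho)=\max\{d_\rho(v_2,v_1),\ d_\rho(v_3,v_2)\}. \]
This function is continuous and nonincreasing. So there is $\rho\in[\rho_0,\Theta]$ such that $g(\rho)<r$ implies $\rho=\rho_0$, and $g(\rho)>r$ implies $\rho=\Theta$. Write $d=d_\rho$. Let $P=P_3$ if $d(v_2,v_1)\ge d(v_3,v_2)$, and $P=P_2$ otherwise. Let $P$ run from $a$ to $b$, and put
\[ S=\{v: d(a,v)\le r/2,\ d(v,b)\le r/2\}. \]
Then $S$ contains $P$. If $g(\rho)\ge r$, then $S$ misses $P_1$ in the first case and $P_4$ in the second. If $g(\rho)\le r$, then $d(b,a)\le r$, so all distances between vertices of $S$ are at most $2r$.

The \emph{near part} of a segment runs from its first to its last vertex in $S$. The near parts cost at most $\rho$ in total: either $\rho=\Theta$, or each costs at most $2r\rho$. If $g(\rho)<r$, they cost less than $\rho_0$. A block with two terminals in $X$ and no crossing piece has all its pieces inside $X$. By the minimality of $\rho_0$, every $X\subseteq S$ therefore satisfies (c).

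\emph{Replacing $d$ by computable distances.} Guess a power of two $\hat\rho\in[\rho/4,\rho/2]$, and give the arcs of $\Gamma^0$ the lengths $l=\ell/\hat\rho$. Let $\phi=\min(1,d(a,\cdot))$. Along a piece of $y$ it decreases by at most the mass of the reverse arc, so its variation on the cycles of $y$ is bounded. By (E1), the numbers
\[ p(uv)=\max\{0,\ \phi(v)-\phi(u)-l(uv)\} \]
on the arcs of $\Gamma^0$ have total at most a constant $C$. Cut $P$ into $n_1$ subpaths of mass at least $\eta$, where the constant $n_1$ is chosen below and $\eta$ after it. Let $A$ be the set of their ends.

\begin{CLM}\label{clm:sinks}
There is a bounded set $Z\subseteq\{\phi\ge r/4\}$ with the following property. Let $p'\ge0$ have total at most $C$, and let all $A$--$Z$ paths in $\Gamma^0$ have $(l+p')$-length at least $r/5$. Then all paths from $A$ to $\{\phi>r/2\}$ have $(l+p')$-length at least $r/20$.
\end{CLM}

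\begin{proof}
Let the \emph{toll} of an arc be $p$ if its head has $\phi\ge r/4$, and $0$ otherwise. Greedily choose paths of $l$-length at most $r/20$, called \emph{lanes}, each covering new toll at least $r/10$. There are at most $10C/r$ lanes. On each lane mark boundedly many arcs of positive toll, including the last one, so that each stretch of unmarked arcs has toll at most a small constant $\kappa$. Let $Z$ consist of the heads of the marked arcs.

Suppose a path $Q$ violates the conclusion. After its last vertex with $\phi<r/4$ it pays toll at least $r/5$, so it pays at least $r/10$ on lanes. From any lane arc of $Q$ with positive toll, continue along the lane to the next head of a marked arc. This continuation must have $p'$-weight above $r/10$. So the arc lies in one of at most $10C/r$ unmarked stretches of its lane. Hence $r/10\le(10C/r)^2\kappa$, which is false for small $\kappa$.
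\end{proof}

Guess $A$ and $Z$. By linear programming, compute $p'\ge0$ of minimum total such that all $A$--$Z$ paths have $(l+p')$-length at least $r/5$. Since $p$ is feasible, the total is at most $C$. Let $\phi'$ be the $(l+p')$-distance from $A$, truncated at $1$. By the claim, $\phi'(v)<r/20$ implies $d(a,v)\le r/2$. The same construction with all arcs reversed gives $\psi'$, which vanishes on $A$, such that $\psi'(v)<r/20$ implies $d(v,b)\le r/2$. Our family consists of the sets
\[ X_\theta=\{v:\max(\phi'(v),\psi'(v))<\theta\}\subseteq S,\qquad r/40<\theta<r/20. \]

All but at most $2\sigma$ of the pieces with an end in $S$ lie in near parts. The near parts are at most $\sigma$ paths of total $l$-length at most $4$. So $\phi'$ and $\psi'$ have bounded variation on the pieces with an end in $S$. Averaging over $\theta$ gives (a).

Every block used by $P$ has two terminals in $S$, so all its pieces have an end in $S$. By (E2), $c^+(K)\le3\rho_0$ and $\rho\ge\rho_0$, the variation of $\phi'$ and $\psi'$ on $P$ is bounded independently of $n_1$. For large $n_1$, both vary by less than $r/40$ on one of the $n_1$ subpaths. They vanish at its ends, so it lies in every $X_\theta$. This gives (b).
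\end{proof}

\begin{LEM}\label{lem:flow}
In a flow star, $x^*$ can be found in polynomial time.
\end{LEM}

\begin{proof}
For a subproblem we compute a list containing the restriction of $x^*$. The list always includes $x^0$. If some arc has mass at least $\eta$, we guess and fix its block, and recurse.

Otherwise we guess $X$ from Lemma~\ref{lem:cut}, and guess and fix the blocks with crossing pieces. In every other block, the total boundary of $x^*$ on $X$ equals that of $x^0$. We thus obtain subproblems on $X$ and on $V'\setminus X$. A block with at most one terminal on each side has a known boundary, and hence a known vector. Each of the two subproblems has lost mass $\eta$ or has no negative cycle.

We try all these options to a bounded depth and combine the lists. The final list has polynomial size, and $x^*$ is its cheapest member with the required residue.
\end{proof}

\subsection{Putting It Together}

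\begin{proof}[Proof of Theorem~\ref{thm:main}]
Section~\ref{sub:star} and Lemmas~\ref{lem:potential} and~\ref{lem:flow} solve $Q(0,G)$ in polynomial time for every $G$. By Lemma~\ref{lem:rows} the same holds for $Q(k,G)$.

A feasible program is unbounded exactly when its linear relaxation is. Otherwise it has an optimum of polynomial encoding length~\cite{Sch}. So we may confine $x$ to a box and search for $t$ in a ball. Turn the inequalities into equations with slack variables. Give each equation and congruence a further nonnegative variable of very large cost that can absorb any violation.

The result has the form~\eqref{eq:param} with $|G|\le\Delta^k$, and $\phi$ is finite everywhere. By Cramer's rule, the value of a row of $W$ on a circuit is $0$, $\pm1$, or a subdeterminant of $T$ with that row appended, up to sign. So $\phi(t)$ can be evaluated as an instance of $Q(k,G)$. By Lemma~\ref{lem:columns} and Proposition~\ref{pro:convic}, we can minimize $\phi$ on each of the boundedly many cosets of $M\Z^k$. If the best solution uses a penalized variable, the program is infeasible. Otherwise it is optimal.
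\end{proof}

\begin{COR}\label{cor:main}
For fixed $k$ and $\Delta$, ILP is solvable in polynomial time on the following integer matrices $A$, even after $k$ arbitrary columns are added.
\begin{itemize}
\item[(i)] $A$ is totally $\Delta$-modular and becomes TU after deleting at most $k$ rows and $k$ columns.
\item[(ii)] $A$ has $n$ columns, all its $n\times n$ subdeterminants are at most $\Delta$ in absolute value, and deleting at most $k$ rows leaves a matrix of rank $n$ whose nonzero $n\times n$ subdeterminants have a common absolute value.
\end{itemize}
\end{COR}

\begin{proof}
The deleted rows and columns can be guessed, since total unimodularity can be tested in polynomial time~\cite{Sch}. This gives (i). For (ii), let $A'$ be the remaining matrix, let $S$ consist of $n$ independent rows of it, and substitute $z=Sx$. Then $T=A'S^{-1}$ is TU. By the Smith normal form, $z\in S\Z^n$ amounts to at most $\log_2\Delta$ congruences with moduli at most $\Delta$. A deleted row $w$ becomes the integer row $|\det S|\,wS^{-1}$. The subdeterminants it creates with $T$ are, up to sign, $n\times n$ subdeterminants of $A$.
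\end{proof}

\section{Lower Bounds and Hardness}

The following reductions are standard. We include them to show what the hypotheses of Theorem~\ref{thm:main} are needed for. Two of them use one system. Given a graph, take $0/1$ variables $x_v$ and $y_e$, the constraints $y_e\le x_v$ for $v\in e$, and the objective $\min\sum_vx_v$. These are difference constraints, so the matrix is TU.

\begin{PRO}\label{pro:np}
ILP is NP-hard on TU systems with one additional inequality with coefficients in $\{0,1\}$. It is also NP-hard on TU systems with one congruence whose modulus is given in binary.
\end{PRO}

\begin{proof}
Add $\sum_ey_e\ge\binom q2$ to the system above. The optimum is at most $q$ exactly when the graph has a clique on $q$ vertices. For the second statement, write a \textsc{Subset Sum} instance with positive numbers $a_i$ and target $s\ge0$ as $0\le x\le1$ and $\sum a_ix_i\equiv s$ modulo $1+s+\sum a_i$.
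\end{proof}

\begin{PRO}\label{pro:w1}
ILP on TU systems with $k$ congruences modulo $2$ is W[1]-hard when parameterized by $k$.
\end{PRO}

\begin{proof}
Take an instance of \textsc{Multicolored Clique} with $q$ color classes. For each pair of classes, require that an odd number of the edges between them have $y_e=1$. A solution of cost at most $q$ selects one vertex of each class, and these vertices are pairwise adjacent. Conversely, a multicolored clique gives such a solution. Here $k=\binom q2$.
\end{proof}

\section{Concluding Notes}

We have shown that total unimodularity tolerates a constant number of arbitrary variables, bounded congruences and inequalities with bounded subdeterminants, all at the same time. The degree of the polynomial depends on the directed grid theorem and is enormous, so the result is a classification and not a practical method.

Shevchenko's conjecture remains open, since matrices with bounded subdeterminants need not have small backdoors to total unimodularity. Incidence matrices of graphs without two disjoint odd cycles are an example. A natural next step is to extend Lemmas~\ref{lem:hit} and~\ref{lem:frac} to such signed-graphic systems. We also do not know whether backdoors without congruences admit a fixed-parameter algorithm, since Proposition~\ref{pro:w1} does not apply to them.

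\end{document}
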